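\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Harmonic Map Heat Flow and the Frontier of the\\ Weil-Petersson Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{rmk}{\par\smallskip\noindent{\bf Remark}\ }{\par\smallskip}
\newenvironment{pf}{\par\smallskip\noindent{\bf Proof}\ }{\hfill Q.E.D.\par\medskip}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\map}{\mathrm{Map}(\Sigma)}

\begin{document}
\maketitle

\begin{abstract}
We study the harmonic map heat flow into the Weil-Petersson completion of
Teichm\"uller space. On a closed manifold, for every monodromy and all $L^2$
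initial data, the flow is smooth in one stratum for all positive times. It
converges to a harmonic map into the stratum given by the canonical reduction
system. We also determine how regular a domain must be for its harmonic maps
to stay in one stratum. A Lipschitz metric suffices, a metric that is H\"older
of every order less than one does not, and in the cocompact equivariant case
only a weak Harnack inequality is needed.
\end{abstract}

\section{Introduction}

The Weil-Petersson metric on a Teichm\"uller space $\T$ is negatively curved
but incomplete. Its completion $\Tbar$ is a CAT(0) space, stratified by the
Teichm\"uller spaces of nodal surfaces. Yamada~\cite{Y} stated two theorems
about this space: an open geodesic segment never changes stratum, and every
pseudo-Anosov mapping class has an axis in $\T$. Complete proofs were given by
Daskalopoulos and Wentworth~\cite{DW1} and by Wolpert~\cite{W2}.

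Both theorems concern harmonic maps from one-dimensional domains, while
applications to rigidity require higher dimensions. For surface domains see
\cite[\S 5]{DW2}. Daskalopoulos and Mese~\cite{DM2} proved in all dimensions
that the singular set of a harmonic map into $\Tbar$ has codimension at least
two. Sun~\cite{S} recently proved that a harmonic map from a smooth Riemannian
domain takes its values in a single stratum. Together with the existence
theorem of~\cite{DW1}, this is the strongest earlier form of Yamada's theorems
known to us. For CAT(0) targets the heat flow was constructed by
Mayer~\cite{May} and Jost~\cite{J}, and its Lipschitz regularity was proved
in~\cite{LSSW,ZZ}. These results do not say whether the flow meets the
frontier $\partial\T=\Tbar\setminus\T$.

Our main result, Theorem~\ref{flow}, is the Eells-Sampson theorem~\cite{ES}
for $\Tbar$. Take a closed manifold, any representation of its fundamental
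group in the mapping class group, and any equivariant $L^2$ map into $\Tbar$.
At positive times the heat flow is smooth and pinches exactly the curves that
were pinched almost everywhere at time zero. As $t\to\infty$ it converges, and
the additional curves pinched in the limit form the canonical reduction
system. In particular, every loop in a pseudo-Anosov class flows to the axis
without leaving $\T$. Behind this is a local statement, Theorem~\ref{local}:
each time slice of a solution lies in one stratum. Its time-independent case
is Sun's theorem, which we do not use.

One would like the single stratum property for harmonic maps from arbitrary
domains. Theorem~\ref{local} proves it for Lipschitz metrics.
Theorem~\ref{counter} shows that in dimension three and higher it fails for a
metric of class $C^\gamma$ for all $\gamma<1$; the codimension two bound fails
there as well. In the cocompact equivariant setting of the axis theorem,
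however, it holds whenever a weak Harnack inequality is available
(Theorem~\ref{rough}). This covers measurable metrics, polyhedra and RCD
spaces.

Several of our tools come from elsewhere. We use Almgren's frequency function
in the parabolic form of Poon~\cite{Po}, with the device of~\cite{AKS,GL} for
Lipschitz metrics. The idea of attaching a frequency to the part of the map
normal to a stratum is from~\cite{DM2}. Convexity of the length of a curve
crossing a node was used for geodesics in~\cite{DW1}. The iteration in
Theorem~\ref{local} is in the spirit of Domar~\cite{Do}. Lemma~\ref{layer}
adapts the counterexamples to unique continuation of Pli\'s, Miller, Mandache
and Filonov~\cite{Pl,Mi,Man,Fi}. The existence theorems of~\cite{DW1} are an
input to the convergence part of Theorem~\ref{flow}.

\section{Background}

Let $\Sigma$ be an oriented surface of finite type whose components have
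negative Euler characteristic. We allow $\Sigma$ to be disconnected, in which
case $\T$ is a product. Write $\map$ for the group of orientation-preserving
mapping classes. A \emph{curve} is an isotopy class of essential nonperipheral
simple closed curves. Two curves \emph{cross} if $i(\alpha,\beta)>0$, and a
\emph{multicurve} is a set of curves no two of which cross. We use the
following facts, together with the collar lemma~\cite{Bu}.

\smallskip\noindent
(A) \cite{Mas,DW1,W2} The space $\Tbar$ is the disjoint union of convex strata
$\T_\sigma$, one for each multicurve $\sigma$, whose curves are said to be
\emph{pinched} there. The closure $\Tbar_\sigma$ is the completed
Teichm\"uller space of $\Sigma\setminus\sigma$. Near a point of $\T_\sigma$
the topology is that of the Fenchel-Nielsen coordinates of a pants
decomposition containing $\sigma$, with the twists about $\sigma$
unrestricted.

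\smallskip\noindent
(B) \cite{W1,W3} The length $\ell_\alpha:\Tbar\to[0,\infty]$ is continuous.
It is zero on $\T_\sigma$ exactly when $\alpha\in\sigma$, and infinite exactly
when $\alpha$ crosses a curve of $\sigma$. Both $\ell_\alpha$ and
$\ell_\alpha^{1/2}$ are convex, and the Hessian of $\ell_\alpha$ is positive
definite on the factor containing $\alpha$. The space $\T$ is exhausted by
compact convex sets, and
$d(\cdot,\Tbar_\sigma)^2\le2\pi\sum_{\alpha\in\sigma}\ell_\alpha$.

\smallskip\noindent
(C) \cite{W3} Let $\lambda=\operatorname{grad}\ell_\alpha^{1/2}$ and let $J$
be the complex structure. Uniformly on $\{\ell_\alpha\le1\}$, the norm
$\|\lambda\|$ is bounded and
\[
\nabla_U\lambda=3\ell_\alpha^{-1/2}\langle J\lambda,U\rangle J\lambda
+O(\ell_\alpha^{3/2}\|U\|).
\]
In particular the functions $\min(\ell_\alpha^{1/2},1)$ are uniformly
Lipschitz.

\smallskip
Harmonic means locally energy minimizing in the sense of~\cite{KS}. For a
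domain metric of low regularity, the energy is defined by tracing the
pull-back tensor of~\cite{KS} with that metric. We consider two local settings
on a connected $n$-manifold $(\Omega,g)$. In each, $f$ is locally a uniform
limit of maps into $\T$, which we call \emph{approximants}.

\smallskip\noindent
(P) The metric is smooth and $\mathcal I$ is an interval, open on the left.
The map $f:\Omega\times\mathcal I\to\Tbar$ is a \emph{weak solution} of the
heat flow. By this we mean that near each point it is a uniform limit of
smooth $\T$-valued solutions of $\partial_tf=\tau(f)$, where $\tau$ is the
tension field.

\smallskip\noindent
(E) The metric is locally Lipschitz and $f:\Omega\to\Tbar$ is harmonic. We
regard $f$ as independent of time.

\smallskip
In (E), harmonic maps are locally Lipschitz, with a bound depending on the
energy and on $g$ (\cite{DM1}; see also~\cite{BF}). Approximants are obtained
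as follows. On a small ball, project the boundary values of $f$ to a compact
convex set $K\subset\T$ and solve the Dirichlet problem. The solution $f_K$
has values in $K$, has no more energy than $f$, and lies in $W^{2,p}_{loc}$
for all finite $p$. Since $d(f,f_K)$ is subharmonic, $f_K\to f$ uniformly as
$K$ exhausts $\T$. For a smooth metric this shows that harmonic maps are weak
solutions. We will see in Section~5 that the flow of Mayer and Jost on a
closed manifold is one too.

In both settings the approximants locally satisfy
\begin{equation}\label{lip}
|df|+|\partial_tf|\le C
\end{equation}
with a uniform constant. In (P) this is the usual consequence of the
inequality $(\Delta-\partial_t)d^2(f,q)\ge2|df|^2$, the local energy
inequality and the Bochner formulas. If $\varphi$ is convex on $\Tbar$ and
Lipschitz near the image of $f$, then $\varphi\circ f$ is a subsolution of the
heat equation, because this holds for the approximants.

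For $z=(x,t)$ put $Q_r(z)=B_r(x)\times(t-r^2,t]$. We use two standard
consequences of the local maximum principle and the weak Harnack
inequality~\cite{Li}. Let $v\ge0$ be a continuous subsolution on $Q_{2r}(z)$,
and let $\eta>0$. If $v>0$ on at most a fraction $\eta$ of $Q_r(z)$, then
\begin{equation}\label{G1}
\sup_{Q_{r/2}(z)}v\le C\eta^{1/2}\sup_{Q_r(z)}v .
\end{equation}
If $v=0$ on at least a fraction $\eta$ of $Q_r(z)$, then for some
$\theta=\theta(\eta)>0$,
\begin{equation}\label{G2}
v(z)\le(1-\theta)\sup_{Q_{2r}(z)}v .
\end{equation}

\section{Behavior of Length Functions near the Frontier}

In the first two propositions, $p\in\T_\sigma$ and $\alpha\in\sigma$. The
curves $\beta,\beta'$ cross $\alpha$ and no other curve of $\sigma$. Such
curves always exist.

\begin{prop}\label{sets}
Put $K_A=\{\ell_\beta\le A\}$ for $A\ge1$. There are $c>0$ and a neighborhood
$\mathcal V$ of $p$ such that:

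(i) $d(p,K_A)\ge ce^{-A/4}$;

(ii) if $q\in\mathcal V$, $0<\e\le1$, $\ell_\alpha(q)^{1/2}\ge\e$ and
$d(q,K_A)\le c\e^2$, then $q\in K_{2A}$.
\end{prop}

\begin{pf}
On $K_A$ the collar lemma gives $\sinh(\ell_\alpha/2)\ge1/\sinh(A/2)$. With
(C) this proves (i).

Represent a tangent vector by a harmonic Beltrami differential $\nu$. The
first variation of length gives $|d\ell_\beta(\nu)|\le C\int_\beta|\nu|$. The
mean value inequality gives $|\nu|\le C\|\nu\|/\iota$ wherever the injectivity
radius is at least $\iota\le1$. On surfaces near $p$, the curves outside
$\sigma$ have length bounded below. Moreover the geodesic $\beta$ avoids the
cusp regions and the collars of $\sigma\setminus\{\alpha\}$. So the
injectivity radius along $\beta$ is at least $\ell_\alpha/C$, and
\[
\|\operatorname{grad}\log\ell_\beta\|\le C/\ell_\alpha\quad\mbox{near }p .
\]
For small $c$ we have $\ell_\alpha^{1/2}\ge\e/2$ on the ball of radius
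$2c\e^2$ about $q$. Hence $\ell_\beta$ varies by a factor of at most $2$ on
this ball, which proves (ii).
\end{pf}

\begin{prop}\label{additive}
The function $\ell_\beta/i(\alpha,\beta)-\ell_{\beta'}/i(\alpha,\beta')$ is
bounded on the intersection of $\T$ with a neighborhood of $p$.
\end{prop}

\begin{pf}
Consider a surface near $p$. The standard collar of $\alpha$ has large
half-width $w$, and its boundary curves have length at most $3$. Cut the
geodesic $\beta$ where it meets $\alpha$. Each piece is homotopic, with
endpoints sliding on $\alpha$, to one of finitely many fixed arcs in
$\Sigma\setminus\sigma$. Outside the collars of $\sigma$, the surfaces near
$p$ are uniformly bi-Lipschitz to $p$ with cusp neighborhoods removed. So the
orthogeodesic in each of these classes has length at most $2w+C$.

In the hyperbolic plane, a piece of $\beta$ stays within a universal distance
of the union of its orthogeodesic and the two lifts of $\alpha$ that it joins.
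Its part outside the collars of these two lifts therefore has bounded length.
Thus, up to a bounded error, $\ell_\beta/i(\alpha,\beta)$ is the average
length of the arcs in which $\beta$ crosses the collar. The same holds for
$\beta'$.

A crossing arc of $\beta$ meets one of $\beta'$ at most $k=i(\beta,\beta')$
times. In the universal cover of the collar they therefore have lifts whose
corresponding endpoints are at most $3(k+1)$ apart. So their lengths differ by
at most $6(k+1)$.
\end{pf}

Next we show that a length function cannot vanish to infinite order along $f$.

\begin{prop}\label{order}
In setting (P) or (E), let $u=\ell_\alpha^{1/2}\circ f$ and $z_0=(x_0,t_0)$.
Suppose that $u(z_0)=0$ and that $x_0$ is in the closure of
$\{u(\cdot,t_0)>0\}$. Then there are $R,r_0,m>0$ with
\[
\sup_{Q_r(z)}u\ge r^m\qquad\mbox{for all }z\in Q_R(z_0),\ 0<r\le r_0 .
\]
\end{prop}

\begin{pf}
Put $\mathbf a=\langle\lambda,\cdot\rangle$,
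$\mathbf b=\langle J\lambda,\cdot\rangle$ and
$P=\mathbf a\otimes\mathbf a+\mathbf b\otimes\mathbf b$. Since $J$ is
parallel, (C) gives
\[
\nabla_U\mathbf a=3\ell_\alpha^{-1/2}\mathbf b(U)\,\mathbf b,\qquad
\nabla_U\mathbf b=-3\ell_\alpha^{-1/2}\mathbf b(U)\,\mathbf a,
\]
up to errors $O(\ell_\alpha^{3/2}\|U\|)$. The singular terms cancel in
$\nabla P$, so
\begin{equation}\label{parallel}
\nabla P=O(\ell_\alpha^{3/2}).
\end{equation}

Fix a small cylinder $Q_{4R_0}(z_0)$ on which the approximants satisfy
(\ref{lip}) and $\ell_\alpha\le1$. Fix a cutoff $\zeta\ge0$, equal to $1$ on
$B_{2R_0}(x_0)$ and supported in $B_{3R_0}(x_0)$. From now on $f$ denotes an
approximant and $z=(x,t)\in Q_{R_0}(z_0)$. The constants will depend on
neither. We evaluate $f$ at time $t-s$, where $0<s\le R_0^2\le1$.

\emph{The weight.} In (P) let $\xi$ be the distance from $x$. In (E) make an
affine change of coordinates so that $x=0$ and $g(0)=\Id$, and let $\xi$ be
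the Euclidean norm. Put
\[
\mu=|\nabla\xi|_g^2,\qquad G=s^{-n/2}e^{-\xi^2/4s},\qquad
V=\frac{\xi\nabla\xi}{2s\mu},\qquad W=\partial_s+V .
\]
In (P) we have $\mu=1$. In (E) the function $\mu$ is Lipschitz and
$\mu=1+O(\xi)$. In both cases
\begin{gather*}
\tau(f)=-\mu\,\partial_sf,\qquad \nabla G=-\mu GV,\\
\nabla V=\frac{\Id+O(\xi)}{2s},\qquad \partial_sG+\dv(GV)=O(\xi/s)\,G .
\end{gather*}
By the last formula, the $s$-derivative of $\int\psi\zeta G$ is
$\int(W\psi)\zeta G$ up to two errors. One is
$O(\int(\xi/s)|\psi|\zeta G)$. The other comes from $\nabla\zeta$ and is
$O(e^{-c_0/s})$ for bounded $\psi$, with a fixed $c_0\in(0,1)$.

\emph{Two identities.} Write $f_i=df(e_i)$ for an orthonormal frame $e_i$ of
$\Omega$, and put
\[
\omega=\mathbf b\circ df,\qquad e=\sum_i P(f_i,f_i)=|\nabla u|^2+|\omega|^2,
\]
\[
H=\int\mu u^2\zeta G,\qquad D=\int e\,\zeta G,\qquad
I=\int\mu\,u\,(Wu)\,\zeta G .
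\]
By (C),
\[
\dv(G\nabla u)=G\bigl(-\mu Wu+3|\omega|^2/u+O(u^3)\bigr).
\]
Multiplying by $u\zeta$ and integrating gives
\begin{equation}\label{Iform}
I=\int(|\nabla u|^2+3|\omega|^2)\zeta G+O(H+e^{-c_0/s}).
\end{equation}
Next, (\ref{lip}) gives $|Wf|\le C(1+\xi/s)$. Using (\ref{parallel}) and the
symmetry of the second fundamental form of $f$, we obtain
\begin{align*}
We&=2\sum_i P(\nabla_iWf,f_i)-e/s+O\bigl((1+\xi/s)(e+u^2)\bigr),\\
G^{-1}\dv\bigl(G\,P(Wf,df)\bigr)&=\sum_i P(\nabla_iWf,f_i)-\mu P(Wf,Wf)
+O\bigl((1+\xi/s)u^2\bigr).
\end{align*}
Also $I^2\le H\int\mu P(Wf,Wf)\zeta G$ by the Cauchy-Schwarz inequality.
With $'=d/ds$, it follows that
\begin{equation}\label{raw}
\begin{split}
H'&=2I+O\Bigl(\int(\xi/s)u^2\zeta G+e^{-c_0/s}\Bigr),\\
D'&\ge\frac{2I^2}H-\frac Ds
-C\Bigl(\int(1+\xi/s)(e+u^2)\zeta G+e^{-c_0/s}\Bigr).
\end{split}
\end{equation}

\emph{The frequency.} Put $L=\log(C_0/H)$, with $C_0\ge1$ so large that
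$L\ge1$, and put $N=1+sD/H$. Suppose that $sL\le c_0$, so that
$e^{-c_0/s}\le CH$. Where $\xi^2\le8sL$ we have $1+\xi/s\le C\sqrt{L/s}$. The
integral of $(1+\xi/s)G$ over the remaining region is at most
$Cs^{-1/2}e^{-L}$. So (\ref{Iform}) and (\ref{raw}) become
\begin{gather*}
D-CH\le I\le3D+CH,\qquad sH'=2sI+O(\sqrt{sL}\,H),\\
(sD)'\ge2sI^2/H-C\sqrt{sL}\,(D+H).
\end{gather*}
The first of these implies $I(I-D)\ge-CH(D+H)$. Therefore
\[
sN'\ge2s^2I(I-D)/H^2-C\sqrt{sL}\,N\ge-C\sqrt{sL}\,N .
\]
Let a dot denote $-s\,d/ds$. We have shown that whenever $sL\le c_0$,
\begin{equation}\label{ode}
N-C_1\le\dot L\le C_1N,\qquad \dot N\le C_1\sqrt{sL}\,N .
\end{equation}

Set $Y=s(L+4C_1N)$ and $y_0=\min(c_0,(4C_1)^{-2})$. When $Y\le y_0$,
(\ref{ode}) gives
\[
\dot Y\le-Y+Y/4+C_1Y^{3/2}\le-Y/2 .
\]
So if $Y(s_1)\le y_0$, then $Y(s)\le y_0(s/s_1)^{1/2}$ for all $s\le s_1$.
Integrating (\ref{ode}), we find first that $N(s)\le3N(s_1)\le C/s_1$, and
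then that
\begin{equation}\label{poly}
H(s)\ge cs^{m_1}\qquad(s\le s_1).
\end{equation}
Here $c>0$ and $m_1\ge1$ depend only on a lower bound for $s_1$.

\emph{The starting scale.} Fix $\delta>0$ with $(1+8C_1)\delta\le y_0/2$. By
hypothesis, the limit map has $u>0$ at points $(y,t_0)$ with $y$ arbitrarily
close to $x_0$. Choose such a $y$, and then $R$, sufficiently small in terms
of $\delta$. Integrating over a small ball about $y$ gives
$H(s)\ge c'e^{-\delta/2s}$. This holds for all small $s$, all
$z\in Q_R(z_0)$ and all approximants close to the limit map.

Hence $sL\le\delta$ on $[s_2,2s_2]$ for a small fixed $s_2$. Since
$L(s_2)-L(2s_2)\le\delta/s_2$, some $s_1$ in this interval has
$\dot L(s_1)\le2\delta/s_1$ by the mean value theorem. By (\ref{ode}),
$Y(s_1)\le(1+8C_1)\delta+8C_1^2s_2$, which is at most $y_0$ if $s_2$ is small.
So (\ref{poly}) holds uniformly.

Finally take $s=r^3$. The part of $H(s)$ coming from outside $B_r(x)$ is
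$O(e^{-1/Cr})$. Thus $\sup_{Q_r(z)}u\ge r^{2m_1}$ for small $r$, and this
passes to the limit map.
\end{pf}

On a closed manifold the same computation gives backward uniqueness.

\begin{prop}\label{back}
Let $M$ be a closed Riemannian manifold and let $\rho:\pi_1M\to\map$ fix the
curve $\alpha$. Let $f:\widetilde M\times(t_1,t_0]\to\Tbar$ be a locally
uniform limit of smooth $\rho$-equivariant solutions with values in $\T$. If
$\ell_\alpha\circ f$ vanishes identically at time $t_0$, then it vanishes
identically.
\end{prop}

\begin{pf}
The set of times at which $u$ vanishes identically is closed. So it suffices
to show that this set contains $[t_0-s_1,t_0]$ for small $s_1$. On such an
interval the approximants have $u\le1$. Repeat the derivation of
(\ref{Iform}) and (\ref{raw}) on $M$, with $V=0$ and $G=\zeta=\mu=1$. This
gives
\[
H'=2I,\qquad D-CH\le I\le3D+CH,\qquad D'\ge2I^2/H-CH .
\]
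So $N=1+D/H$ satisfies $N'\ge-CN$ and $H'\le CNH$. Since $D$ is bounded,
\[
H(0)\ge H(s_1)\exp\bigl(-C-C/H(s_1)\bigr).
\]
Along the approximants $H(0)\to0$, and hence $H(s_1)\to0$.
\end{pf}

\section{Heat Flow, Harmonic Maps and the Frontier Set $\partial\T$}

\begin{thm}\label{local}
Let $\Omega$ be a connected Riemannian manifold.

(a) If the metric is smooth and $f:\Omega\times\mathcal I\to\Tbar$ is a weak
solution of the heat flow, then for every $t\in\mathcal I$ the image of
$f(\cdot,t)$ lies in a single stratum.

(b) If the metric is locally Lipschitz, then the image of every harmonic map
$\Omega\to\Tbar$ lies in a single stratum.
\end{thm}

\begin{pf}
Suppose not. Then for some curve $\alpha$ and some time $t_0$, the zero set of
$u=\ell_\alpha^{1/2}\circ f$ in $\Omega\times\{t_0\}$ has a boundary point
$z_0$. Take $R,r_0,m$ from Proposition~\ref{order}. Take
$\beta,K_A,\mathcal V,c$ from Proposition~\ref{sets} at $p=f(z_0)$. Shrink $R$
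so that $f(Q_{2R}(z_0))\subset\mathcal V$ and $u\le1$ on $Q_{2R}(z_0)$. Choose
$\eta$ so that $C\eta^{1/2}\le2^{-(2m+1)}$ in (\ref{G1}). For small
$\delta>0$ put $\e=\delta^{2m+1}$.

We first claim that for each $z\in Q_R(z_0)$ there is
$r\in[\delta^2,\delta]$ such that $u>\e$ on more than a fraction $\eta$ of
$Q_r(z)$. Otherwise we could apply (\ref{G1}) to $(u-\e)_+$ at all the radii
$2^{-j}\delta\ge\delta^2$. This would give $u\le2\delta^{2m+1}$ on
$Q_{\delta^2/2}(z)$. For small $\delta$ this is less than $(\delta^2/2)^m$,
contrary to Proposition~\ref{order}.

Now consider the subsolutions $v_A=d(f,K_A)$, which decrease with $A$. Suppose
that for some $R'\in[R/2,R]$,
\begin{equation}\label{ind}
v_A\le c\,\delta^{2(2m+1)}\quad\mbox{on }Q_{R'}(z_0).
\end{equation}
By Proposition~\ref{sets}(ii), $v_{2A}$ vanishes wherever $u>\e$ in this
cylinder. The claim and (\ref{G2}) then give
\[
v_{2A}(z)\le(1-\theta)\sup_{Q_{2\delta}(z)}v_{2A}
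\quad\mbox{whenever }Q_{2\delta}(z)\subset Q_{R'}(z_0).
\]
Iterating $k=\lfloor\delta^{-1/2}\rfloor$ times, we get
$v_{2A}\le(1-\theta)^k$ on $Q_{R'-2\sqrt\delta}(z_0)$. For all sufficiently
small $\delta$, this implies (\ref{ind}) with $(A,\delta,R')$ replaced by
$(2A,\delta^3,R'-2\sqrt\delta)$.

Fix such a $\delta$ with $\sum_{j\ge0}2\delta^{3^j/2}<R/2$. The union of the
sets $K_A$ is dense, so $v_A\to0$ uniformly on $Q_R(z_0)$ by Dini's theorem.
Thus (\ref{ind}) holds with $R'=R$ for some $A$. By induction,
$v_{2^jA}(z_0)\le c\,\delta^{3^j}$ for every $j$. But
Proposition~\ref{sets}(i) gives $v_{2^jA}(z_0)\ge c\,e^{-2^jA/4}$. For large
$j$ this is a contradiction.
\end{pf}

The next theorem shows that the stratum in (a) can change with time, and that
the regularity in (b) is sharp in the H\"older scale.

\begin{thm}\label{counter}
Let $p_\infty\in\partial\T$.

(a) There is a weak solution of the heat flow on $(-1,1)\times(0,2)$ which is
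smooth with values in $\T$ for $t<1$, and equals $p_\infty$ for $t\ge1$.

(b) For every $n\ge3$ there is an $n$-dimensional box, with a metric of class
$C^\gamma$ for all $\gamma<1$, and a Lipschitz harmonic map from the box to
$\Tbar$, which sends one side of a hyperplane into $\T$ and the other side to
$p_\infty$.
\end{thm}

\begin{rmk}
The dimension in (b) cannot be lowered. On a surface, a bounded measurable
uniformly elliptic metric becomes conformally Euclidean after a quasiconformal
change of coordinates, and then Theorem~\ref{local} applies. We do not know
whether Theorem~\ref{local}(a) holds for Lipschitz metrics.
\end{rmk}

\begin{pf}
For $p\in\T$, almost every geodesic through $p$ is complete. Indeed,
$\exp_p^{-1}$ extends to a $1$-Lipschitz map on $\Tbar$, and $\partial\T$ is a
countable union of manifolds of codimension at least two. So the directions
from $p$ to $\partial\T$ form a null set. We can therefore choose points
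$p_j\in\T$ converging to $p_\infty$ as fast as we wish, together with complete
geodesics $c_j:\R\to\T$ satisfying $c_j(0)=p_j$ and $c_j(1)=p_{j+1}$.

For (a) we use Tychonoff's series. Let $g_j$ be a function of Gevrey order
$3/2$ which equals $0$ for $t\le1-2^{-j}$ and $1$ for $t\ge1-2^{-j-1}$. Then
\[
w_j(x,t)=\sum_{k\ge0}g_j^{(k)}(t)\,x^{2k}/(2k)!
\]
solves the heat equation and takes the same constant values on these two
ranges of time. Put $f=c_j\circ w_j$ for $1-2^{-j}\le t\le1-2^{-j-1}$,
$j\ge0$, and put $f=p_\infty$ for $t\ge1$. Let $f^{(j)}$ agree with $f$ up to
the end of the $j$-th interval and equal $p_{j+1}$ afterwards. These maps are
smooth solutions in $\T$. They converge uniformly to $f$ if
$d(p_j,p_{j+1})\sup|w_j|\to0$.

For (b) we need an elliptic substitute for $w_j$.

\begin{lem}\label{layer}
For arbitrarily small values of $b>0$, there are a symmetric matrix field $A$
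and a smooth function $w$ on $[-1,1]^2\times\R$, with coordinates $(x,y,z)$,
such that $\dv(A\nabla w)=0$ weakly and
\[
w=0\mbox{ for }z\le0,\qquad w=1\mbox{ for }z\ge b,\qquad
A=\Id\mbox{ for }z\notin(0,b).
\]
Moreover $|A-\Id|\le1/2$, and $\|A\|_{C^\gamma}\le C_\gamma$ for every
$\gamma<1$, with $C_\gamma$ independent of $b$.
\end{lem}

Granting the lemma, stack such layers with $\sum b_j<\infty$, and put $A=\Id$
below and above the stack. The metric $g=(\det A)A^{-1}$ is of class
$C^\gamma$ for all $\gamma<1$. It satisfies $\sqrt{\det g}\,g^{-1}=A$, so the
function $w_j$ of the $j$-th layer is $g$-harmonic in that layer. Choose the
points $p_j$ so that $d(p_j,p_{j+1})\|w_j\|_{C^1}\le2^{-j}$. Put
$f=c_j\circ w_j$ in the $j$-th layer, $f=p_0$ below the stack and $f=p_\infty$
above it. Then $f$ is Lipschitz.

The truncations $f^{(j)}$, defined as before, are smooth weakly harmonic maps
into $\T$. They minimize energy because the energy is convex along geodesic
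homotopies. They converge to $f$ uniformly and in energy, and
$|df^{(j)}|\le|df|$. Let $h$ agree with $f$ outside a compact set. Interpolate
along geodesics from $f^{(j)}$ to $h$, using a cutoff equal to $1$ on that
set. This gives competitors for $f^{(j)}$ whose energies have upper limit at
most $E(h)$. Hence $E(f)\le E(h)$, and $f$ is harmonic. For $n>3$ take the
product of the domain with a cube.
\end{pf}

\begin{pf}[of Lemma~\ref{layer}]
Let $m_0$ be large and put $\kappa=m_0^3$. For $m\in\mathbf Z$ put
\[
\nu_m=m_0+|m|,\qquad \eta_m=\operatorname{sgn}(m)(\nu_m^3-\kappa),\qquad
h_m=\frac1{\nu_m\log^2\nu_m}.
\]
Then $k_m=(\kappa^2+\eta_m^2)^{1/2}\asymp\nu_m^3$ and
$\delta_m=\eta_{m+1}-\eta_m\asymp\nu_m^2$. The sum $b=\sum h_m$ tends to zero
as $m_0\to\infty$. Divide $(0,b)$ into consecutive intervals $J_m$ of length
$h_m$. Let $\Lambda_m(z)$ be affine of slope $\eta_m$, with $\Lambda_0=0$ and
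$\Lambda_m=\Lambda_{m+1}$ at the midpoint of $J_m$. The functions
\[
Y_m=e^{\kappa y-\Lambda_m(z)}\cos(\eta_my+\kappa z)
\]
are harmonic. Over $J_m$ we will pass from $Y_m$ to $Y_{m+1}$.

Drop the index from $\nu,h,k,\delta$, and let $s\in[0,1]$ be the affine
coordinate on $J_m$. Call $[0,\frac18]$, $[\frac38,\frac58]$ and $[\frac78,1]$
the three \emph{zones}. Fix a smooth function $\psi(s)$ equal to $1$ on the
outer zones and to $-1$ on the middle zone. Put
\[
\Phi=\Lambda_m+\delta h\,\psi,\qquad X=e^{\kappa y-\Phi(z)}\cos kx,\qquad
a=\frac{\kappa^2+\Phi_z^2-\Phi_{zz}}{k^2}.
\]
Then $X$, $Y_m$ and $Y_{m+1}$ all solve $\dv(A_0\nabla\,\cdot\,)=0$, where
$A_0=\operatorname{diag}(a,1,1)$. We have $a=1$ on the zones, and everywhere
$|a-1|\le C/\nu$ and $|a_z|\le C/(\nu h)$.

Let $\chi(s)$ rise from $0$ to $1$ inside the middle zone. Let $\chi_0(s)$
equal $1$ on $[\frac18,\frac78]$ and vanish near $0$ and $1$. Over $J_m$ put
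\[
w=(1-\chi)Y_m+\chi Y_{m+1}+\chi_0X .
\]
The error $\mathcal E=\dv(A_0\nabla w)$ is supported in the zones.

The \emph{amplitude} of each of the three terms is its exponential factor,
which does not depend on $x$. In the three zones the leading terms are $Y_m$,
$X$ and $Y_{m+1}$ respectively, and each appears there with coefficient $1$.
Since $|\Lambda_{m+1}-\Lambda_m|\le\delta h/2$ on $J_m$, the other terms
present have amplitude smaller by a factor of at least $e^{\delta h/2}$. As
$\delta h\asymp\nu/\log^2\nu$, this factor exceeds every power of $\nu$. The
gradient of the leading term has norm exactly $k_m$ or $k_{m+1}$ times its
amplitude. So in the zones $|\nabla w|$ is at least $k/2$ times the leading
amplitude.

The vector field $F=(\int_0^x\mathcal E\,dx',0,0)$ has divergence $\mathcal E$
and is supported in the zones. Together with its first derivatives, it is
bounded by $\nu^Ce^{-\delta h/2}$ times the leading amplitude. Put
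\[
B=\frac{F\otimes\nabla w+\nabla w\otimes F}{|\nabla w|^2}
-\frac{(F\cdot\nabla w)\,\nabla w\otimes\nabla w}{|\nabla w|^4}
\]
in the zones, and $B=0$ elsewhere. Then $B\nabla w=F$ and
$\|B\|_{C^1}\le\nu^Ce^{-\delta h/2}$. Hence $A=A_0-B$ satisfies
$\dv(A\nabla w)=0$.

To obtain different constants at the two ends, add $\e\chi$ to $w$ over $J_0$,
and add $\e$ over all later intervals, before defining $F$. For small $\e>0$
the bounds above are unaffected. As $|m|\to\infty$ we have
$\Lambda_m\ge c\nu_m^3/\log^2\nu_m$ on $J_m$. So $w$ extends smoothly by $0$
for $z\le0$ and by $\e$ for $z\ge b$. The flux $A\nabla w$ is continuous, so
the equation holds weakly everywhere. Now divide $w$ by $\e$.

Finally, over $J_m$ we have $|A-\Id|\le C/\nu$ and $|\nabla A|\le C/(\nu h)$,
and $A=\Id$ near the ends of $J_m$. The $C^\gamma$ seminorm of $A$ is
therefore at most $C\sup_m\nu_m^{-1}h_m^{-\gamma}\le C_\gamma$.
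\end{pf}

\section{Equivariant Maps and Mapping Class Group Actions}

The examples of Theorem~\ref{counter} depend on boundary values. We now show
that neither phenomenon occurs when the domain is cocompact.

Let $X$ be a connected, locally connected, locally compact metric space. We
say that a continuous map $f:X\to\Tbar$ has the \emph{Harnack property} if the
following holds. For every connected open set $U\Subset X$, every compact
$K\subset U$ and every nonempty open $O\subset U$, there is $\theta>0$ such
that
\begin{equation}\label{harnack}
\inf_K\,(M-\varphi\circ f)\ge\theta\,\inf_O\,(M-\varphi\circ f)
\end{equation}
for all convex Lipschitz functions $\varphi$ on $\Tbar$ and all constants
$M\ge\sup_U\varphi\circ f$.

\begin{thm}\label{rough}
Let $\Gamma$ act properly discontinuously and cocompactly on $X$, and let
$\rho:\Gamma\to\map$ be a homomorphism. Then every $\rho$-equivariant map with
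the Harnack property takes its values in a single stratum. If $\rho(\Gamma)$
preserves no nonempty multicurve, this stratum is $\T$.
\end{thm}

\begin{rmk}
The Harnack property holds whenever the functions $\varphi\circ f$ are
subharmonic and $X$ supports a weak Harnack inequality. This is the case for
continuous harmonic maps from manifolds with bounded measurable uniformly
elliptic metrics, by the approximation of Section~2. It is also the case for
harmonic maps from admissible Riemannian polyhedra~\cite{EF,Fu} and from
$\mathrm{RCD}(K,N)$ spaces~\cite{Gi,MS}.
\end{rmk}

\begin{pf}
Suppose that $Z=\{\ell_\alpha\circ f=0\}$ is neither empty nor all of $X$. Let
$\Gamma_\alpha\subset\Gamma$ be the stabilizer of $\alpha$. Over a compact set
whose translates cover $X$, the map $f$ pinches only finitely many curves.
Hence $Z/\Gamma_\alpha$ is compact.

Choose a $\Gamma_\alpha$-invariant family $(x_i,U_i',U_i,\beta_i)$, with
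finitely many orbits, having the following properties.
\begin{itemize}
\item The sets $U_i'\Subset U_i\Subset X$ are connected open neighborhoods of
$x_i\in Z$, and the $U_i'$ cover $Z$.
\item Every curve pinched somewhere on $\overline U_i$ is pinched at $x_i$.
\item The curve $\beta_i$ crosses $\alpha$ and no other curve pinched at
$x_i$.
\end{itemize}
There are finitely many orbits of pairs with
$\overline U_i\cap\overline U_j\ne\emptyset$, so all constants below can be
chosen independently of the indices.

Put $\varphi_i=\ell_{\beta_i}/i(\alpha,\beta_i)$. Then $\varphi_i\circ f$ is
finite and continuous on $\overline U_i\setminus Z$. By
Proposition~\ref{additive}, $\varphi_i\le\varphi_j+C$ on a
$\delta$-neighborhood of $f(\overline U_i\cap\overline U_j)$, for some
$\delta>0$. The functions
\[
\varphi_i^k(q)=\inf_{q'}\,\bigl(\varphi_i(q')+k\,d(q,q')\bigr)
\]
are convex and Lipschitz, and increase to $\varphi_i$ as $k\to\infty$. Every
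point of $f(\overline U_i)$ is within $\delta/2$ of one fixed sublevel set of
$\varphi_i$. So for such $q$ and large $k$, the infimum may be restricted to
$d(q,q')\le\delta$. Thus the functions $w_i=\varphi_i^k\circ f$ satisfy
\[
w_i\le w_j+C\quad\mbox{on }\overline U_i\cap\overline U_j ,
\]
where $C$, like all later constants, is independent of $k$.

Let $M_k=\sup_i\sup_{U_i'}w_i$, which is finite. A point of $U_i$ lies either
in some $U_j'$ or in the compact set
$\overline U_i\setminus\bigcup_jU_j'$, which misses $Z$. In both cases
$w_i\le M_k+C$ at that point. Put
\[
d_i=\inf_{U_i'}\,(M_k+C-w_i),\qquad\mbox{so that}\quad\inf_id_i=C .
\]
If $U_i'\not\subset Z$, apply (\ref{harnack}) with a fixed open set
$O\Subset U_i'\setminus Z$. This gives $d_i\ge\theta M_k-C'$. If $U_i'$ meets
$U_j'$, apply it with $O=U_i'\cap U_j'$. This gives $d_i\ge\theta(d_j-C)$.

Every $U_i'$ is joined by a chain of overlapping members of the cover to one
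that is not contained in $Z$. Otherwise the union of the members reachable
from $U_i'$ would be an open and closed subset of $X$ contained in $Z$. By
invariance, the chains can be taken to have bounded length. Hence
$d_i\ge\theta'M_k-C''$ for all $i$, with $\theta'>0$, and so $M_k$ is bounded.
This is impossible, because $w_i(x_i)\to\infty$ as $k\to\infty$.

So $f$ pinches each curve everywhere or nowhere. By equivariance, the pinched
multicurve is invariant.
\end{pf}

We come to the main theorem. Let $M$ be a closed connected smooth Riemannian
manifold, let $\Gamma=\pi_1M$, and let $\rho:\Gamma\to\map$ be any
homomorphism. The equivariant $L^2$ maps $\widetilde M\to\Tbar$ form a CAT(0)
space $L^2_\rho$. On it the energy $E=\frac12\int_M|df|^2$ is convex and lower
semicontinuous. The \emph{heat flow} $f_t$ is its gradient
flow~\cite{May,J}. It is a contraction semigroup, continuous at $t=0$, and it
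satisfies
\begin{equation}\label{gf}
E(f_t)\to\inf E,\qquad \|d(f_0,f_1)\|_{L^2}^2\le E(f_0)-\inf E .
\end{equation}
By convexity of the energy, a smooth solution in $\T$ satisfies the
variational inequality that characterizes this flow, and so coincides with it.

Given $f_0\in L^2_\rho$, let $\sigma_0$ be the multicurve of all curves that
$f_0$ pinches almost everywhere. Among the curves of
$\Sigma\setminus\sigma_0$, consider those with finite $\Gamma$-orbit. Let
$\sigma_1$ consist of those among them that cross none of the others. This is
the canonical reduction system of the action on $\Sigma\setminus\sigma_0$;
see~\cite{I}.

\begin{thm}\label{flow}
For every $\rho$ and every $f_0\in L^2_\rho$ the following hold.

(a) For $t>0$ the heat flow takes its values in $\T_{\sigma_0}$, and is a
smooth solution of $\partial_tf=\tau(f)$ there.

(b) As $t\to\infty$, the maps $f_t$ converge uniformly to a harmonic map with
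values in $\T_{\sigma_0\cup\sigma_1}$. If $\sigma_1$ is empty, the convergence
is smooth.
\end{thm}

\begin{pf}
The set $\Tbar_{\sigma_0}$ is closed, convex and invariant. Projection to it
increases neither energy nor distance. So the minimizing steps that define the
flow stay in $\Tbar_{\sigma_0}$. Replacing $\Sigma$ by
$\Sigma\setminus\sigma_0$, we may assume that $\sigma_0$ is empty.

\emph{Proof of (a).} Let $f$ be as in Proposition~\ref{back}, but without
assuming that $\rho$ fixes a curve. Suppose $f$ pinches $\alpha$ at one point
at time $t_0$. By Theorem~\ref{local}, the whole slice lies in a stratum
$\T_\sigma$ with $\alpha\in\sigma$, and $\sigma$ is invariant. Applying
Proposition~\ref{back} on a finite cover of $M$, we conclude:
\begin{equation}\label{star}
\mbox{$f$ pinches $\alpha$ everywhere, at all times in $(t_1,t_0]$.}
\end{equation}

First let $f_0$ be smooth with values in $\T$. Suppose that the smooth
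solution has a finite maximal interval $[0,t_0)$. The Bochner formulas bound
its first derivatives, so it extends continuously to time $t_0$ as a map into
$\Tbar$. On $(t_0/2,t_0]$ the extension is the uniform limit of the smooth
solutions $f(\cdot,t-1/k)$. By (\ref{star}) it pinches no curve at time $t_0$.
So the image of a compact fundamental domain stays in a compact subset of
$\T$, and the solution continues past $t_0$. Thus it exists for all time.

Since $\T$ is contractible and dense in $\Tbar$, smooth equivariant maps into
$\T$ are dense in $L^2_\rho$. The distance between two smooth solutions is a
subsolution on $M$. So $L^2$ convergence of the initial data gives uniform
convergence at times bounded away from zero. Hence for any $f_0\in L^2_\rho$
the flow is a locally uniform limit of smooth equivariant solutions for $t>0$.

If the flow pinched a curve $\alpha$ at a positive time, then (\ref{star}) and
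continuity at $t=0$ would give $\alpha\in\sigma_0$. So it has values in $\T$,
and it is smooth by (\ref{lip}) and parabolic regularity. By the Bochner
formula, the maps $f_t$ with $t\ge1$ are uniformly Lipschitz.

\emph{Proof of (b).} Let $\kappa$ be a multicurve that is maximal among those
whose curves have finite orbits. It contains $\sigma_1$. Passing to a finite
cover of $M$, we may assume that $\Gamma$ fixes each curve of $\kappa$ and
each component of $\Sigma\setminus\kappa$. Let $\mathcal H\subset L^2_\rho$ be
the closed convex set of energy minimizers.

\emph{Step 1: $\mathcal H$ is not empty.} On a component of
$\Sigma\setminus\kappa$ other than a pair of pants, no curve has a finite
orbit. By \cite[Theorem 4.6]{MP}, the induced group either contains two
independent pseudo-Anosov elements, or is virtually cyclic and contains a
pseudo-Anosov element. In the first case there is an equivariant energy
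minimizer into the corresponding factor of $\Tbar_\kappa$, by
\cite[Corollary 1.3]{DW1}. In the second case the group preserves the unique
axis given by \cite[Theorem 1.1]{DW1}, and Hodge theory provides a minimizer
with values in this line. The product of these maps minimizes energy in
$\Tbar_\kappa$. By projection, it also minimizes in $\Tbar$.

\emph{Step 2: every $h\in\mathcal H$ pinches $\sigma_1$.} By
Theorem~\ref{local}, $h$ is a smooth harmonic map into a stratum $\T_\sigma$
with $\sigma$ invariant. Suppose $\alpha\in\sigma_1\setminus\sigma$. Then
$\alpha$ crosses no curve of $\sigma$, so it lies in a component $\Sigma'$ of
$\Sigma\setminus\sigma$. The function $\ell_\alpha\circ h$ is subharmonic on
$M$, hence constant. By strict convexity, the $\Sigma'$-factor of $h$ is
constant. So $\Gamma$ acts on $\Sigma'$ through a finite group. A curve of
$\Sigma'$ crossing $\alpha$ then has finite orbit, which contradicts
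$\alpha\in\sigma_1$.

\emph{Step 3: the candidate limit.} Let $h_t$ be the point of $\mathcal H$
nearest to $f_t$, and let $c_t$ be its $L^2$ distance from $f_t$. The points
of $\mathcal H$ are fixed by the flow. So for $t<t'$, the projection
inequality in CAT(0) spaces gives
\[
\|d(h_t,h_{t'})\|^2\le\|d(f_{t'},h_t)\|^2-c_{t'}^2\le c_t^2-c_{t'}^2 .
\]
Hence $c_t$ decreases to a limit $c$, the maps $h_t$ converge to some
$h\in\mathcal H$, and $\|d(f_t,h)\|\to c$.

Let $\beta$ be a curve with finite orbit, and let $\ell$ be the sum of the
lengths over this orbit. By the maximum principle, the maps $f_t$ with $t\ge1$
have values in one invariant closed convex set $K=\{\ell\le C\}$. Projection
to $K$ preserves $\mathcal H$ and does not increase the distance to $f_t$. So
$h_t$, and therefore $h$, has values in $K$. Thus no curve pinched by $h$
crosses $\beta$. With Step 2, this shows that $h$ has values in
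$\T_{\sigma_1}$.

\emph{Step 4: $c=0$.} For $t\ge1$ the distance $d(f_t,h)$ is uniformly
bounded. Fix a small $\e>0$, and let $g_t$ be the pointwise geodesic
interpolation $(1-\e)h+\e f_t$. These maps are uniformly Lipschitz and
uniformly close to $h$, and $E(g_t)\to\min E$ by convexity. For small $\e$,
the curves outside $\sigma_1$ have lengths bounded below along all the $g_t$.

Pass to a sequence $t\to\infty$ along which, for each $\alpha\in\sigma_1$, the
functions $d(g_t,\Tbar_\alpha)$ converge uniformly on $M$ to a function
$\psi_\alpha$. By (\ref{gf}), flowing $g_t$ for unit time moves it by an $L^2$
distance tending to zero. Along that flow the distance to $\Tbar_\alpha$ is a
subsolution. Hence $\psi_\alpha\le e^{\Delta}\psi_\alpha$. The two sides have
the same integral, so they are equal, and $\psi_\alpha$ is constant.

Let $\sigma'=\{\alpha\in\sigma_1:\psi_\alpha=0\}$, and let $\hat g_t$ be the
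projection of $g_t$ to $\Tbar_{\sigma'}$. By (B) and (C),
$d(g_t,\hat g_t)\to0$ uniformly. Also, for large $t$, the maps $\hat g_t$ have
values in a fixed thick part of $\T_{\sigma'}$, where all curves outside
$\sigma'$ have length bounded below. Fix $x_0\in\widetilde M$. The point
$\hat g_t(x_0)$ is close to $h(x_0)$. So by (A), a product $\phi_t$ of Dehn
twists about $\sigma_1\setminus\sigma'$ moves it into a fixed compact subset
of $\T_{\sigma'}$. These twists commute with $\rho(\Gamma)$.

By Mumford compactness and the Arzel\`a-Ascoli theorem, a subsequence of
$\phi_t\hat g_t$ converges uniformly to an equivariant map $h'$ into
$\T_{\sigma'}$. By lower semicontinuity, $h'\in\mathcal H$. Step 2 now forces
$\sigma'=\sigma_1$. So the $\phi_t$ are trivial and $g_t\to h'$. Consequently
\[
c\le\lim\|d(f_t,h')\|=\lim\|d(f_t,g_t)\|=(1-\e)c ,
\]
and $c=0$.

Thus $f_t\to h$ in $L^2$, and the convergence is uniform by the Lipschitz
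bound. If $\sigma_1$ is empty, it is smooth by parabolic regularity.
\end{pf}

\begin{cor}
Let $\Sigma$ be connected and let $f_0:\widetilde M\to\T$ be smooth and
$\rho$-equivariant. Then the heat flow exists in $\T$ for all time. It
converges in $\T$ if and only if $\rho(\Gamma)$ is finite or preserves no
nonempty multicurve. In particular, a path equivariant under a pseudo-Anosov
mapping class converges smoothly to a parametrization of its axis.
\end{cor}

\begin{pf}
If $\rho(\Gamma)$ is finite, every curve has a finite orbit. If it is infinite
and irreducible, it contains a pseudo-Anosov element, so no curve has a finite
orbit. In both cases $\sigma_1$ is empty, and Theorem~\ref{flow} applies.

Conversely, suppose that the limit lies in $\T$ and that a nonempty multicurve
is invariant. Its total length is subharmonic on $M$, hence constant. By
strict convexity the limit map is constant. So $\rho(\Gamma)$ fixes a point of
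$\T$ and is finite.
\end{pf}

\end{document}
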